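\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\title[Discrete Kakeya and Furstenberg problems over all fields]{Incidences in all dimensions and discrete Kakeya and Furstenberg problems over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Szemer\'edi--Trotter theorem for points and lines in every dimension and over every field, in which the only obstruction is concentration of the lines on varieties of bounded degree. There is no $\varepsilon$-loss, and the theorem is sharp in characteristic zero. It implies Zhang's generalization of Bourgain's conjecture to all dimensions. We also solve the discrete Furstenberg set problem over every field, assuming only that no polynomial of low degree vanishes on the lines. In particular, a subset of $\F_p^n$ with $k\geq 2$ points on a line in every direction has $\gtrsim_n p^{\frac{n-1}{2}}k^{\frac{n+1}{2}}$ elements, as Zhang conjectured. The proofs use polynomials in a point and a slope, and a degree reduction that ends at a degree depending only on the dimension.
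\end{abstract}

\section{introduction}

\subsection{Discrete models of the Kakeya conjecture}

A discrete model of the Kakeya conjecture asks how small a set of points can be if it meets each of many lines many times. Dvir \cite{Dvir} settled the finite field model. Guth and Katz \cite{GK1} then proved Bourgain's conjecture: if $N^2$ lines in $\R^3$ have no $N$ in a plane, then it takes $\gtrsim N^3$ points to put $N$ on each line. Zhang \cite{Zhang} showed that in high dimensions it is not enough to exclude concentration in affine subspaces, and proposed the following.

\begin{conj}[{\cite[Conjecture 1.6]{Zhang}}]\label{conj}
For suitable integers $d_{n,s}$ the following holds. Let $L$ consist of $N^{n-1}$ lines in $\R^n$, with fewer than $N^{s-1}$ in any $s$-dimensional variety of degree at most $d_{n,s}$, for $1<s<n$. Then a set with $N$ points on each line of $L$ has $\gtrsim_n N^n$ elements.
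\end{conj}

His main theorem on the Kakeya model gives this conclusion under the stronger hypothesis that the directions of the lines are evenly spread over the sphere.

Behind the conjecture lies the problem of extending the Szemer\'edi--Trotter theorem to high dimensions. The sharp bound in $\R^3$ is due to Guth and Katz \cite{GK2}. Sharir and Solomon \cite{SS} treated $\R^4$ with a subpolynomial loss. Sharir, Sheffer and Solomon \cite{SSS} treated $\R^n$ with an $\varepsilon$-loss and under restrictions on the concentration parameters. The closest result to ours is due to Walsh \cite{Walsh}. He obtained the sharp exponents in $\R^n$ with no loss, and weaker exponents over arbitrary fields, but his bounds require control of the lines on varieties of \emph{every} degree. For three dimensions over other fields see \cite{EH, Kollar}. Very recently Lewko \cite{Lewko} proved the planar Szemer\'edi--Trotter theorem over all fields, and Miao and Xie \cite{MX} independently proved it over prime fields. To our knowledge Conjecture \ref{conj} was open for all $n\geq4$.

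We fix some notation. Throughout, $n\geq 2$, implied constants depend only on $n$, and $K$ is an algebraically closed field. Results over other fields follow by passing to the algebraic closure. We write $p$ for the characteristic of $K$, with the convention that $p=\infty$ in characteristic zero. The letters $P$ and $L$ denote finite sets of points and lines in $K^n$, and $I(P,L)$ is the number of incidences. Put
\[
d_{n,2}=1,\qquad d_{n,s}=\prod_{i=s+1}^{n}(2i)^i\quad(3\leq s\leq n).
\]
Let $B_s$ be the largest number of lines of $L$ in an irreducible $s$-dimensional variety of degree at most $d_{n,s}$. Thus $B_2$ counts coplanar lines and $B_n=|L|$. We call $(P,L)$ a \emph{$(k,r)$-configuration} if $L\neq\emptyset$, every line of $L$ contains at least $k$ points of $P$, and $I(P,L)\geq r|P|$.

\begin{thm}[Main theorem on incidences]\label{main}
There is a constant $C_n$ with the following property. If $(P,L)$ is a $(k,r)$-configuration in $K^n$ with $k,r\geq C_n$ and $k\leq p$, then for some $2\leq s\leq n$,
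\[
B_s\gtrsim rk^{s-2}\min(rk,p).
\]
\end{thm}

\begin{cor}\label{inc}
In characteristic zero,
\[
I(P,L)\lesssim |P|+|L|+\sum_{s=2}^n|P|^{\frac2{s+1}}|L|^{\frac{s-1}{s+1}}B_s^{\frac1{s+1}}.
\]
In characteristic $p$ the same holds after adding to the right side
\[
\sum_{s=2}^n\Big(\big(p^{-1}|P||L|^{s-2}B_s\big)^{\frac1{s-1}}+p^{1-s}|P|B_s\Big).
\]
\end{cor}

For $n=2$ this is Lewko's theorem up to constants. For $n=3$ it extends the Guth--Katz bound to all fields of characteristic zero. In $\R^n$ it is Walsh's bound for lines with the varieties of unbounded degree removed.

\begin{cor}\label{bourgain}
Let $2\leq k\leq N$. Suppose that $|L|=N^{n-1}$, that $B_s\leq N^{s-1}$ for $1<s<n$, and that each line of $L$ contains at least $k$ points of $P$.
\begin{enumerate}
\item[(a)] If $k=N\leq p$, then $|P|\gtrsim N^n$.
\item[(b)] In characteristic zero, $|P|\gtrsim N^{\frac{n-1}2}k^{\frac{n+1}2}$.
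\end{enumerate}
\end{cor}

In particular Conjecture \ref{conj} is true. If one prefers varieties defined over $\R$, one takes the union with the complex conjugate, which at most doubles the degrees.

\subsection{Discrete models of the Furstenberg set problem}

Zhang's second main theorem \cite[Theorem 1.10]{Zhang} is the bound of Corollary \ref{bourgain}(b) for real lines with evenly spread directions. Its proof uses the directions only to show that a polynomial of small degree misses many of the lines, and it uses the topology of $\R^n$ through polynomial partitioning. We show that a single algebraic hypothesis is enough, over any field.

\begin{thm}[Main theorem on Furstenberg sets]\label{furst}
Let $2\leq k\leq N\leq p$ be integers. Suppose that no nonzero polynomial of degree less than $N$ vanishes on all the lines of $L$. If each line of $L$ contains at least $k$ points of $P$, then
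\[
|P|\gtrsim N^{\frac{n-1}2}k^{\frac{n+1}2}.
\]
This is sharp for all $K$, $N$ and $k$.
\end{thm}

If a polynomial vanishes on a line in every direction of $\F_p^n$, then its top degree part vanishes on $\F_p^n$, so its degree is at least $p$. Taking $N=p$ proves the prime field conjecture stated in \cite[\S1.2]{Zhang}.

\begin{cor}\label{prime}
Let $p$ be prime and $2\leq k\leq p$. If $P\subseteq\F_p^n$ has at least $k$ points on some line in every direction, then $|P|\gtrsim p^{\frac{n-1}2}k^{\frac{n+1}2}$.
\end{cor}

The case $n=2$ follows from \cite{Lewko, MX}. For earlier bounds in higher dimensions see \cite{Zhang2, EE}. Gan \cite{Gan} reduced a different Furstenberg problem in $\F_p^n$ to the planar case. There only the number of lines is prescribed, so the lines may fill a proper subspace and the exponents are smaller.

Some questions remain. We do not find the least possible $d_{n,s}$, which is Problem 1.7 of \cite{Zhang}. In positive characteristic we do not claim that Theorem \ref{main} is optimal when $rk>p$, and we do not prove Corollary \ref{bourgain}(b) in its full range. We make no claim about the continuous problems.

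\subsection{Ingredients: independent pencils and degree reduction}

A \emph{pencil} is a set of lines through a specified point, its \emph{centre}. It is \emph{$e$-independent} if for each of its lines some form of degree $e$ vanishes at the directions of all the others but not at the direction of that line. A pencil with at most $e$ lines is always $e$-independent.

\begin{thm}[Counting independent pencils]\label{pencil}
There is a positive integer $C_1=C_1(n)$ with the following property. Let $\kappa\geq n+1$ and $e\geq1$ be integers with $2\kappa e<p$. Let $\Pi$ be a finite family of $e$-independent pencils contained in $L$, in which pencils with the same centre are disjoint. Suppose that each $\ell\in L$ belongs to $k_\ell\geq C_1\kappa$ of them. Then there is a hypersurface $H$ of degree at most $\kappa$ such that
\[
\sum_{\ell\in L,\ \ell\not\subseteq H}k_\ell\lesssim|\Pi|\,|L|^{\frac12}\kappa^{-\frac{n-1}2}.
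\]
\end{thm}

Following Lewko and Miao--Xie, we use polynomials in a point and a slope, and expand them along the lines through a point. To go beyond the plane we study their leading forms at each line of $L$. A line is determined by two of its points, and correspondingly the space of leading forms is controlled by two pencils. This is where the square root comes from. We balance the lines against each other by handicaps, an idea from the work of Yu--Zhao \cite{YZ} and Tidor--Yu--Zhao \cite{TYZ} on joints. Lemma \ref{local} is modelled on the comparison between successive minima and volume of Ambro and Ito \cite{AI}.

The second ingredient deals with the exceptional hypersurface.

\begin{thm}[Reduction to bounded degree]\label{reduce}
There is $\varepsilon_n>0$ with the following property. Let $(P,L)$ be a $(k,r)$-configuration in $K^n$ with $k\leq p$, whose lines lie in a hypersurface of degree at most $\varepsilon_nk$. Then some $P'\subseteq P$ and $L'\subseteq L$ form an $(\varepsilon_nk,\varepsilon_nr)$-configuration whose lines lie in a hypersurface of degree at most $(2n)^n$.
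\end{thm}

The geometric reason is that the points reached from a general point by chains of lines form a variety of bounded degree. Our proof of this adapts the technique of differentiating in a parameter from the boundedness theorems of Nadel \cite{Nadel} and Koll\'ar--Miyaoka--Mori \cite{KMM}, and from Ein--K\"uchle--Lazarsfeld \cite{EKL}.

In Section 2 we deduce the main theorems from the two ingredients, which are proved in Sections 3 and 4. Section 5 contains the sharp examples. From now on $m=n-1$.

\section{Proof of Theorem \ref{main} and Theorem \ref{furst}}

Let $d\geq1$ be an integer. A \emph{$d$-block} is a sequence of lines $\ell_1,\ell_2,\ldots$ which lies in no hypersurface of degree at most $d$, such that for each $i$ some polynomial $G_i$ of degree at most $d$ vanishes on $\ell_1,\ldots,\ell_{i-1}$ but not on $\ell_i$. A set of lines lying in no hypersurface of degree at most $d$ contains a $d$-block, by greedy selection.

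\begin{lem}\label{block}
A $d$-block has $\sim d^{m}$ lines, and $\gtrsim d^m$ of them are not contained in any given hypersurface of degree at most $d/2$.
\end{lem}

\begin{proof}
Let $\lambda_i$ be a linear function that is not constant on $\ell_i$. The polynomials $G_i\lambda_i^j$ with $0\leq j\leq d$ are linearly independent, as one sees by restricting to $\ell_1,\ell_2,\ldots$ in turn. They have degree at most $2d$, so there are $\lesssim d^m$ lines. The lines not contained in a hypersurface of degree at most $d/2$ lie in no hypersurface of degree at most $d'=\lceil d/2\rceil$. Vanishing on a line imposes $d'+1$ conditions, so there are at least $\binom{d'+n}{n}/(d'+1)\gtrsim d^m$ of them. The same count applies to the whole block.
\end{proof}

\begin{proof}[Proof of the bound in Theorem \ref{furst}]
Put $d=N-1$ and replace $L$ by a $d$-block. Two points determine a line, so $|P|^2\geq|L|\gtrsim N^m$. We may therefore assume that $k$ is large.

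Let $e=\lfloor 2d/k\rfloor\geq1$. For $x\in P$, let $\pi_x$ be the pencil of those $\ell_i$ through $x$ for which $G_i|_{\ell_i}$ vanishes to order at most $e$ at $x$. Since $\deg G_i\leq d$, each line belongs to at least $k/2$ of these pencils.

Suppose $\ell_i\in\pi_x$, and let $l\leq e$ be the order of vanishing. The coefficient of $\sigma^l$ in $G_i(x+\sigma v)$ is a form of degree $l$ in $v$. It vanishes at the directions of the earlier lines of $\pi_x$, but not at that of $\ell_i$. Multiplying by a power of a generic linear form makes its degree $e$. These forms make a triangular system, so $\pi_x$ is $e$-independent.

Take $\kappa=\lfloor k/(4C_1)\rfloor$. Then $2\kappa e\leq d<p$ and $\kappa\leq d/2$. Theorem \ref{pencil} and Lemma \ref{block} give $kd^m\lesssim|P|d^{m/2}k^{-m/2}$, as required.
\end{proof}

For Theorem \ref{main} we first prove a dichotomy.

\begin{prop}\label{dich}
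Let $(P,L)$ be a $(k,r)$-configuration in $K^n$, with $k$ and $r$ sufficiently large and $k\leq p$. Then either $|L|\gtrsim rk^{n-2}\min(rk,p)$, or the lines contained in some hypersurface of degree at most $\varepsilon_nk$ carry at least half of the incidences.
\end{prop}

\begin{proof}
We choose a small constant $\gamma$, and then a small constant $\varepsilon\leq\min(\varepsilon_n/3,1/C_1)$. Put
\[
\kappa=\lfloor\varepsilon k\rfloor,\qquad e=\lfloor\min(r,p/(4\kappa))\rfloor,\qquad N=\gamma^2e^2\kappa^m,\qquad I=I(P,L).
\]
If $\varepsilon$ is small and $r$ is large, then $e$ is so large that every $2\kappa$-block has at most $N/2$ lines.

Suppose that $L'\subseteq L$ has at most $N$ lines, and that $Z$ is a set of incidences on these lines, with at least $C_1\kappa$ on each. Divide the incidences of $Z$ at each point into pencils of at most $e$ lines, using at most $|P|+|Z|/e$ pencils in all. Theorem \ref{pencil} gives a hypersurface $H$ of degree at most $\kappa$ with
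\begin{equation}\label{few}
\#\{(x,\ell)\in Z:\ell\not\subseteq H\}\lesssim\gamma(e|P|+|Z|).
\end{equation}
The implied constant does not depend on $\gamma$ or $\varepsilon$.

Call a line \emph{rich} if it has at least $Q=\lceil\max(C_1\kappa,2e|P|/N)\rceil$ points of $P$. Remove $2\kappa$-blocks from the set of rich lines one at a time, and let $L'$ be the union of the blocks removed. Stop when $|L'|\geq N/2$, or when the remaining rich lines lie in a hypersurface $H'$ of degree at most $2\kappa$. In both cases $|L'|\leq N$.

In the first case let $Z$ consist of $Q$ incidences on each line of $L'$. Then $|Z|\geq e|P|$. By Lemma \ref{block} the left side of \eqref{few} is $\gtrsim|Z|$, which is impossible for small $\gamma$.

So the second case occurs. Let $Z$ consist of all the incidences on $L'$. Since $e|P|\leq I$, the left side of \eqref{few} is at most $I/4$ for small $\gamma$. The hypersurface $H\cup H'$ has degree at most $3\kappa\leq\varepsilon_nk$. If its lines carry less than $I/2$ incidences, then the lines that are not rich carry at least $I/4$. Each of them has at least $k\geq C_1\kappa$ points, and hence fewer than $2e|P|/N$. Therefore $r|P|/4\leq2e|P||L|/N$, and
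\[
|L|\geq\frac{rN}{8e}\gtrsim re\kappa^m\gtrsim rk^{n-2}\min(rk,p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Delta_s=\prod_{i=s+1}^n(2i)^i$. Suppose we have found an irreducible variety $W$ of dimension $s$ and degree at most $\Delta_s$ which contains the lines of a $(c_sk,c_sr)$-subconfiguration $(P',L')$, where $c_s\gtrsim1$. We start with $s=n$ and $W=K^n$. The case $s=1$ cannot occur, since then $|L'|=1$ and $I(P',L')\leq|P'|$.

For $s\geq2$ take a generic linear map $\phi:K^n\to K^s$. It maps $W$ onto $K^s$, sends distinct points and lines of the configuration to distinct points and lines, and creates no new incidences. Apply Proposition \ref{dich} in $K^s$.

In the second alternative, Theorem \ref{reduce} gives a further subconfiguration whose lines map into a hypersurface $H\subset K^s$ of degree at most $(2s)^s$. The set $W\cap\phi^{-1}(H)$ has pure dimension $s-1$ and degree at most $\Delta_{s-1}$. The lines in one of its components carry a proportion at least $1/\Delta_{s-1}$ of the incidences of that subconfiguration. We continue with this component in place of $W$.

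So at some $s\geq2$ the first alternative occurs, and $W$ contains $\gtrsim rk^{s-2}\min(rk,p)$ lines of $L$. It remains to show that $W$ is a plane if $s=2$. The directions of the lines in $W$ through a point $x$ are cut out by forms of bounded degree. Thus either there are $O(1)$ such lines, or $W$ is a cone with vertex $x$. An irreducible surface with two vertices is a plane. So if $W$ is not a plane, then $I(P',L')\lesssim|P'|+|L'|$, which is impossible when $C_n$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inc}]
Write $I=I(P,L)$. We may assume $I>2C_n(|P|+|L|)$. We may also assume $p\geq C_n$, since otherwise $I\leq|P||L|\lesssim p^{1-n}|P|B_n$. Discard the lines with fewer than $I/(2|L|)$ points. What remains is a $(k,r)$-configuration with $k=\min(I/(2|L|),p)$ and $r=I/(2|P|)$. Theorem \ref{main} gives one of
\[
B_s\gtrsim\frac{I^{s+1}}{|P|^2|L|^{s-1}},\qquad B_s\gtrsim\frac{pI^{s-1}}{|P||L|^{s-2}},\qquad B_s\gtrsim\frac{p^{s-1}I}{|P|}.
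\]
Only the first can occur in characteristic zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bourgain}]
If $k<C_n$, use $|P|^2\geq|L|$. Otherwise put $r=kN^m/|P|$. If $r<C_n$ both bounds are clear, so we may apply Theorem \ref{main}. In (a) it gives $rN^{s-1}\lesssim N^{s-1}$, so $r\lesssim1$. In (b) it gives $r^2k^{s-1}\lesssim N^{s-1}$, so $r\lesssim(N/k)^{m/2}$.
\end{proof}

\section{Proof of Theorem \ref{pencil}}

Put $M=2e$ and $D=\kappa M$, so that $(n+1)M\leq D<p$. Choose coordinates $x=(t,y)\in K\times K^m$ in which every $\ell\in L$ has an equation $y=b_\ell+ta_\ell$, and write $w_\ell=(a_\ell,b_\ell)\in K^{2m}$.

Let $R$ be the space of polynomials $F(t,y,a)$ of degree at most $D$ in $(t,y)$ and at most $M$ in $a\in K^m$. Then $\dim R\gtrsim D^nM^m$. Substituting $y=b+ta$ turns $F$ into a polynomial in $w=(a,b)$ whose coefficients are polynomials in $t$ of degree at most $D$. Let $\ord_\ell F$ be its order of vanishing at $w_\ell$.

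Given integers $h=(h_\ell)_{\ell\in L}$, called handicaps, let $\Lambda_{\ell,j}$ be the space of degree $j$ Taylor parts at $w_\ell$ of those $F\in R$ for which
\begin{equation}\label{hand}
\ord_{\ell'}F\geq j+h_{\ell'}-h_\ell\qquad\text{for all }\ell'\in L.
\end{equation}
Its elements are forms of degree $j$ in $2m$ variables with coefficients in $K[t]$. Put $\Lambda_\ell=\bigoplus_{j\geq0}\Lambda_{\ell,j}$.

\begin{lem}[Balancing the lines]\label{balance}
One can choose $h$ so that $\dim\Lambda_\ell\geq\dim R/|L|$ for every $\ell\in L$.
\end{lem}

\begin{proof}
For $\lambda\in\mathbb Z$ let $R_h^\lambda$ consist of the $F$ with $\ord_\ell F\geq\lambda+h_\ell$ for all $\ell$. Put
\[
\Psi(h)=\sum_\lambda\lambda\dim(R_h^\lambda/R_h^{\lambda+1}).
\]
Let $h'$ be obtained by increasing $h_\ell$ by one. Then $R_h^\lambda/R_{h'}^\lambda\cong\Lambda_{\ell,\lambda+h_\ell}$, which is zero if $\lambda+h_\ell<0$. Summation by parts gives $\Psi(h)-\Psi(h')=\dim\Lambda_\ell$.

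If $J$ bounds the orders of all nonzero $F\in R$, then $\Psi(h)\leq(J-\max_\ell h_\ell)\dim R$. Hence $\Psi(h)+\frac{\dim R}{|L|}\sum_\ell h_\ell$ is bounded above. It takes values in $|L|^{-1}\mathbb Z$, so it attains a maximum. Comparing a maximizer $h$ with $h'$ proves the lemma.
\end{proof}

Fix such an $h$. To bound $\dim\Lambda_\ell$ from above we measure degrees in each direction. Let $S$ be a space of polynomials of bounded degree in a vector variable, with coefficients in some $K$-algebra. For a vector $u$, let $\nu_S(u)$ be the least $q\geq0$ with $\partial_u^qS=0$. This is unchanged by scaling $u$, and $\nu_S(u+u')\leq\nu_S(u)+\nu_S(u')$ by the binomial theorem.

A \emph{minimal basis} $u_1,u_2,\ldots$ is obtained by letting $u_i$ minimize $\nu_S$ outside the span of $u_1,\ldots,u_{i-1}$. We fix one and put $\vol(S)=\prod_i\nu_S(u_i)$.

\subsection{The estimate at one point}

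Let $\pi\in\Pi$ and $\ell\in\pi$. Let $S^{d}_{\ell,j}$ be the space of degree $j$ Taylor parts at $a_\ell$ of the polynomials $f\in K[a]$ of degree at most $d$ with
\[
\ord_{a_{\ell'}}f\geq j+h_{\ell'}-h_\ell\qquad\text{for all }\ell'\in\pi.
\]
Put $S_{\pi,\ell}=\bigoplus_jS^{2M}_{\ell,j}$. This space is closed under differentiation.

\begin{lem}\label{local}
For every $\pi\in\Pi$ we have $\sum_{\ell\in\pi}\vol(S_{\pi,\ell})\leq(3M)^m$.
\end{lem}

\begin{proof}
By independence there are polynomials $g_\ell$ of degree at most $e$ that equal $1$ at $a_\ell$ and $0$ at the other slopes of $\pi$. Multiplying by $g_\ell(a)\lambda(a-a_\ell)$ shows that $\lambda S^{2M}_{\ell,j}\subseteq S^{3M}_{\ell,j+1}$ for every linear form $\lambda$.

Consider an $\ell$ with $S=S_{\pi,\ell}\neq0$, and let $u_1,\ldots,u_m$ be its minimal basis. Write $\nu_i=\nu_S(u_i)$. If $u$ is outside the span of $u_1,\ldots,u_{i-1}$, then $\partial_u^{\nu_i-1}S\neq0$. Since $2M<p$, differentiating gives a form in $S$ of degree $\nu_i-1$ that is nonzero at $u$. So some element of $S^{3M}_{\ell,\nu_i}$ is nonzero at $u$. The common zeros of $S^{3M}_{\ell,\nu_i}$ therefore lie in a subspace of dimension $i-1$.

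Choosing generic $\Phi_i\in S^{3M}_{\ell,\nu_i}$ for $i=m,m-1,\ldots,1$ in turn, we get forms whose only common zero is the origin. Thus $K[a]$ is a free module of rank $\prod_i\nu_i=\vol(S)$ over $K[\Phi_1,\ldots,\Phi_m]$. Take a homogeneous basis $\{\psi\}$, and an integer $q$ exceeding all the degrees $\deg\psi$. Differentiation also gives $\Phi_0=1\in S$. Let $f_0,\ldots,f_m$ be polynomials of degree at most $3M$ which give rise to $\Phi_0,\ldots,\Phi_m$.

For a large integer $T$ we attach to $\ell$ the polynomials
\[
f=g_\ell^q\,\psi(a-a_\ell)\,f_0^{c_0}\cdots f_m^{c_m},\qquad c_0+\cdots+c_m=T.
\]
There are $\binom{T+m}m\vol(S)$ of them, and their leading forms at $a_\ell$ are linearly independent. For each of them the function $\ell'\mapsto\ord_{a_{\ell'}}f-Th_{\ell'}$ on $\pi$ has a strict minimum at $\ell$.

The polynomials attached to all the lines of $\pi$ are linearly independent. Indeed, in a nontrivial relation pick a term for which the minimum is least, say one attached to $\ell$. The Taylor part of the corresponding degree at $a_\ell$ involves only terms attached to $\ell$, and gives a relation between their leading forms.

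All these polynomials have degree at most $3MT+C$, with $C$ independent of $T$. So
\[
\binom{T+m}m\sum_{\ell\in\pi}\vol(S_{\pi,\ell})\leq\binom{3MT+C+m}m.
\]
Now let $T\to\infty$.
\end{proof}

For $\ell\in L$ and $\tau\in K$, write $\nu=\nu_{\Lambda_\ell}$, and let $\nu_\tau$ be the same function for $\Lambda_\ell$ reduced modulo $(t-\tau)^M$. Thus $\nu_\tau\leq\nu$.

\begin{lem}\label{link}
If $\ell\in\pi$ and $\pi$ has centre $(\tau,y_0)$, then $\nu_\tau(u,-\tau u)\leq\nu_{S_{\pi,\ell}}(u)$ for all $u\in K^m$.
\end{lem}

\begin{proof}
Use the coordinates $\sigma=t-\tau$ and $\beta=b+\tau a-y_0$. The lines $\ell'\in\pi$ become the points $(a,\beta)=(a_{\ell'},0)$, and the vector $(u,-\tau u)$ becomes $(u,0)$. For $F$ satisfying \eqref{hand}, expand
\[
F(\tau+\sigma,\,y_0+\beta+\sigma a,\,a)=\sum_{i,\alpha}\sigma^i\beta^\alpha f_{i,\alpha}(a).
\]
Then $\deg f_{i,\alpha}\leq M+i$, and $f_{i,\alpha}$ has order at least $j-|\alpha|+h_{\ell'}-h_\ell$ at $a_{\ell'}$. So modulo $\sigma^M$, the degree $j$ Taylor part of $F$ is a sum of terms $\sigma^i\beta^\alpha\Phi(a)$ with $\Phi\in S_{\pi,\ell}$.
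\end{proof}

\subsection{The estimate along one line}

Call $\ell$ \emph{low} if $\Lambda_{\ell,j}=0$ for all $j>(n+1)M$.

\begin{lem}\label{line}
Let $\ell$ be low. For all but $O(\kappa)$ values $\tau\in K$, we have $\nu(u)\lesssim\nu_\tau(u)$ for every $u\in K^{2m}$.
\end{lem}

\begin{proof}
Write $N=2m$. Let $u_1,\ldots,u_N$ be a minimal basis for $\nu$, with values $\nu^{(1)}\leq\cdots\leq\nu^{(N)}\leq(n+1)M+1$. Let $E_i$ be the span of $u_i,\ldots,u_N$. For a small constant $c>0$, call $\tau$ \emph{$i$-bad} if $\nu_\tau(u)\leq c\nu^{(i)}$ for some nonzero $u\in E_i$.

Suppose that $\tau$ is not $i$-bad for any $i$. Take $u=\sum_{i\leq l}c_iu_i$ with $c_l\neq0$. Removing the first $i-1$ terms from $u$ gives
\[
c\nu^{(i)}\leq\nu_\tau(u)+\nu^{(1)}+\cdots+\nu^{(i-1)}\qquad(i\leq l).
\]
By induction $\nu^{(i)}\lesssim\nu_\tau(u)$ for $i\leq l$, and so $\nu(u)\lesssim\nu_\tau(u)$. It therefore suffices to fix $i$ and count the $i$-bad values.

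Put $E=E_i$ and $q=\lfloor c\nu^{(i)}\rfloor$. If $q=0$, then $(t-\tau)^M$ divides all of $\Lambda_\ell\neq0$ at each bad $\tau$, so there are at most $D/M=\kappa$ of them. Assume $q\geq1$ and put $j=2Nq$. We take $c$ so small that $(2N)^Nj<\min(\nu^{(i)},e)$. Let $\Omega$ be an algebraic closure of $K(t)$. Below, $\Phi$ ranges over the homogeneous elements of $\Lambda_\ell$, and $\Phi^{[l]}$ is its $l$-th derivative in $t$.

\smallskip
\emph{Step 1. For each nonzero $z\in E\otimes\Omega$ there are $\Phi$ and $l<e$ with $\partial_z^j\Phi^{[l]}\neq0$.}

Suppose not. Set $j_0=j$, $e_0=e$, $j_{g+1}=2Nj_g$ and $e_{g+1}=e_g-Nj_g$. Then $e_N\geq1$. Let $T_g$ be the span of the $z\in E\otimes\Omega$ with $\partial_z^{j_g}\Phi^{[l]}=0$ for all $\Phi$ and all $l<e_g$. We have $0\neq T_0\subseteq T_1\subseteq\cdots$, so $T_g=T_{g+1}$ for some $g<N$.

Let $\F$ be the field generated over $K(t)$ by the entries of the reduced echelon basis of $T_g$. It is finitely generated of transcendence degree one over $K$, so it has a nonzero $K$-derivation $\theta$. Let $z$ be one of the basis vectors, and put $z'=\theta z$, $z''=\theta z'$ and $A=Nj_g$. By the binomial theorem $\partial_z^A\Phi^{[l]}=0$ for $l<e_g$.

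Applying $\theta$ to the coefficients of $\partial_z^\alpha\partial_{z'}^\beta\Phi^{[l]}$ gives
\[
\alpha\,\partial_z^{\alpha-1}\partial_{z'}^{\beta+1}\Phi^{[l]}+\beta\,\partial_z^\alpha\partial_{z'}^{\beta-1}\partial_{z''}\Phi^{[l]}+(\theta t)\,\partial_z^\alpha\partial_{z'}^\beta\Phi^{[l+1]}.
\]
Apply $\partial_{z'}$ to this expression. We see that if $1\leq\alpha<p$ and $\partial_z^\alpha\partial_{z'}^\beta$ kills both $\Phi^{[l]}$ and $\Phi^{[l+1]}$, then $\partial_z^{\alpha-1}\partial_{z'}^{\beta+2}$ kills $\Phi^{[l]}$. After $A$ such steps, $\partial_{z'}^{2A}\Phi^{[l]}=0$ for $l<e_g-A$. Hence $z'\in T_{g+1}=T_g$. The pivot entries of $z'$ vanish, so $z'=0$.

Thus $\theta$ kills all the entries, which forces $\theta t\neq0$. Applying $\theta$ repeatedly to $\partial_z^A\Phi=0$ now gives $\partial_z^A\Phi^{[l]}=0$ for every $l$. Since $D<p$, Taylor's formula shows that $\partial_z^A$ kills the coefficient of each power of $t$ in $\Phi$. These are polynomial equations for $z$ over $K$, so by the Nullstellensatz they have a nonzero solution $u\in E$. Then $\nu(u)\leq A<\nu^{(i)}$, contrary to the minimality of $u_i$.

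\smallskip
\emph{Step 2. Counting the bad values.}

Consider the partial derivatives $\partial_w^\alpha\Phi^{[l]}$ with $l<e$ that have degree $j$ in $w$, restricted to $E$. All degrees are less than $p$, so by Step 1 these forms have no nonzero common zero in $E\otimes\Omega$. Let $d=\dim E$. Then $d$ generic $K$-linear combinations $\Psi_1,\ldots,\Psi_d$ of them have no such zero either. Their resultant $\rho\in K[t]$ is therefore nonzero.

We use two standard properties of the resultant of $d$ forms of degree $j$ in $d$ variables \cite{Jou}. It is homogeneous of degree $dj^{d-1}$ in the coefficients, and a linear substitution multiplies it by the $j^d$-th power of the determinant. In particular $\deg\rho\leq dj^{d-1}D$. Moreover, in each term of the resultant, the exponents of the first variable attached to the $dj^{d-1}$ factors add up to $j^d$.

Let $\tau$ be bad, with vector $u$, and use a basis of $E$ that begins with $u$. Each $\partial_u^q\Psi_g$ is divisible by $(t-\tau)^e$. Hence so is every coefficient of $\Psi_g$ whose first exponent is at least $q$. In a term of the resultant, the other factors contribute at most $dj^{d-1}q\leq j^d/2$ to the sum of the first exponents. So at least $j^{d-1}/2$ factors are divisible by $(t-\tau)^e$, and $\rho$ vanishes to order at least $ej^{d-1}/2$ at $\tau$. There are therefore at most $2dD/e=4d\kappa$ bad values.
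\end{proof}

\subsection{Conclusion}

We need the following case of the containment theorem of Ein--Lazarsfeld--Smith \cite{ELS} and Hochster--Huneke \cite{HH}, which holds in every characteristic.

\begin{thm}\label{contain}
Let $\mathfrak a$ be the homogeneous ideal of a finite set of points in $\mathbb P^n$. A form that vanishes to order at least $nM$ at each of the points belongs to $\mathfrak a^M$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{pencil}]
We first put all the lines that are not low in a hypersurface. If there are any, let $\ell$ be one with the least handicap. By \eqref{hand}, some nonzero $F\in R$ has $\ord_{\ell'}F>(n+1)M$ for every line $\ell'$ that is not low. Differentiating $F(t,y,a)$ at most $M$ times in $a$ gives a nonzero polynomial in $(t,y)$ alone. It has degree at most $D$ and vanishes to order at least $nM$ at each point of these lines. Apply Theorem \ref{contain} to $\kappa+1$ points on each of them. The ideal $\mathfrak a$ must contain a nonzero form of degree at most $D/M=\kappa$, and this defines the required $H$.

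Now let $\ell$ be low. Take two pencils $\pi,\pi'$ containing $\ell$, whose centres have first coordinates $\tau\neq\tau'$ that are not exceptional in Lemma \ref{line}. The subspaces $\{(u,-\tau u)\}$ and $\{(u,-\tau'u)\}$ of $K^{2m}$ are complementary. So the minimal bases of $S_{\pi,\ell}$ and $S_{\pi',\ell}$ together give a basis $v_1,\ldots,v_{2m}$ of $K^{2m}$. In the corresponding coordinates, each element of $\Lambda_\ell$ has degree less than $\nu(v_i)$ in the $i$-th variable, because its total degree is less than $p$. By Lemmas \ref{balance}, \ref{link} and \ref{line},
\[
\frac{D^nM^m}{|L|}\lesssim\dim\Lambda_\ell\leq(D+1)\prod_i\nu(v_i)\lesssim D\vol(S_{\pi,\ell})\vol(S_{\pi',\ell}).
\]
Therefore all but $O(\kappa)$ of the pencils containing $\ell$ satisfy
\[
\vol(S_{\pi,\ell})\gtrsim\kappa^{m/2}M^m|L|^{-1/2}.
\]
For large $C_1$ this is at least $k_\ell/2$ pencils. Summing over the low lines and using Lemma \ref{local} finishes the proof.
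\end{proof}

\section{Proof of Theorem \ref{reduce}}

Put $A=(2n)^n$. We first treat an idealized situation, in which the lines are replaced by derivations of a field.

\begin{lem}\label{leaf}
Let $\Theta$ be a set of derivations of a field $\F$ of characteristic zero. Let $\mathfrak g$ be the $\F$-span of $\Theta$ and its iterated commutators, and let $x\in\F^n$. Assume that
\begin{enumerate}
\item[(i)] $\dim_\F\mathfrak g\leq2n-1$;
\item[(ii)] $\theta^2x=0$ for all $\theta\in\Theta$;
\item[(iii)] the vectors $\theta x$ with $\theta\in\mathfrak g$ span a proper subspace of $\F^n$.
\end{enumerate}
Then $x$ is a zero of a nonzero polynomial of degree at most $A$ whose coefficients are killed by $\Theta$.
\end{lem}

\begin{proof}
Let $d=\dim\mathfrak g$, and let $s<n$ be the dimension of the subspace in (iii). Choose $v_1,\ldots,v_d\in\F$ so that the functionals $\theta\mapsto\theta v_j$ form a basis of $\mathfrak g^*$, with $v_1,\ldots,v_s$ among the coordinates of $x$. Let $\partial_1,\ldots,\partial_d$ be the dual basis of $\mathfrak g$. Their commutators lie in $\mathfrak g$ and kill every $v_j$, so they vanish. Also $\partial_jx=0$ for $j>s$.

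Let $\mathcal R=\F[[\epsilon_1,\ldots,\epsilon_d]]$, and let $T:\F\to\mathcal R$ be the Taylor homomorphism $Tf=\sum_\alpha(\partial^\alpha f)\epsilon^\alpha/\alpha!$. For $\theta=\sum c_j\partial_j$ put $\theta'=\sum T(c_j)\,\partial/\partial\epsilon_j$. Then $\theta'T=T\theta$, and $\theta\mapsto\theta'$ preserves commutators. Let $\partial_j$ act on power series through their coefficients, and put $\lambda_j=\partial_j-\partial/\partial\epsilon_j$. The $\lambda_j$ kill the image of $T$, and commute with each other and with the $\partial/\partial\epsilon_l$.

Let $V$ be the space of all $Q(Tx)$, where $Q$ is a polynomial over $\F$ of degree at most $A$. We have $\lambda_j(Q(Tx))=(\partial_jQ)(Tx)$, so $\lambda_jV\subseteq V$. By (ii), $(\theta')^{A+1}V=0$ for $\theta\in\Theta$. The series $Tx$ involves only $\epsilon_1,\ldots,\epsilon_s$, and
\[
\binom{dA+s}s\leq\frac{(2nA)^{n-1}}{(n-1)!}<\frac{A^n}{n!}<\binom{A+n}n.
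\]
So there is a $Q\neq0$ for which $f=Q(Tx)$ vanishes to order greater than $dA$. We will show that $f=0$.

Define local $\F$-algebra homomorphisms $\phi_i:\mathcal R\to\F[[\tau_1,\ldots,\tau_i]]$ as follows. Let $\phi_0$ be evaluation at $0$. If some $\theta\in\Theta$ is such that $\theta'$ does not preserve $\ker\phi_i$, put
\[
\phi_{i+1}(g)=\sum_{l\geq0}\phi_i\big((\theta')^lg\big)\frac{\tau_{i+1}^l}{l!}.
\]
The kernels form a strictly decreasing chain of primes, so the process stops at some $i\leq d$. The last kernel is stable under each $\theta'$, hence under their commutators, and hence under all the $\partial/\partial\epsilon_j$. A proper ideal with this property is zero.

It is thus enough to prove by induction that
\begin{equation}\label{chain}
\phi_i(\lambda^\alpha f)=0\qquad\text{for }|\alpha|\leq(d-i)A.
\end{equation}
This holds for $i=0$ by the choice of $f$. The map $\phi_i$ is a substitution $\epsilon\mapsto\epsilon(\tau)$ with $\epsilon(0)=0$, and the chain rule gives
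\[
\partial_j\phi_i(g)=\phi_i(\lambda_jg)+\sum_l\big(\delta_{jl}+\partial_j\epsilon_l(\tau)\big)\,\phi_i\Big(\frac{\partial g}{\partial\epsilon_l}\Big).
\]
The matrix in this formula is the identity at $\tau=0$, so it is invertible. Thus if $\phi_i$ kills $g$ and all the $\lambda_jg$, it kills all the $\partial g/\partial\epsilon_l$. By induction on $|\beta|$, \eqref{chain} implies $\phi_i(\partial_\epsilon^\beta\lambda^\alpha f)=0$ for $|\alpha|+|\beta|\leq(d-i)A$.

Now let $|\alpha|\leq(d-i-1)A$. Then $\phi_i$ kills $(\theta')^l\lambda^\alpha f$ for $l\leq A$, and this element is zero for $l>A$. This proves \eqref{chain} for $i+1$. Hence $f=0$.

The polynomials $Q$ of degree at most $A$ with $Q(Tx)=0$ therefore form a nonzero $\F$-vector space, which is stable under the $\partial_j$. The coefficients of its reduced echelon basis are killed by every $\partial_j$. Setting $\epsilon=0$ completes the proof.
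\end{proof}

Next we show that finitely many of the hypotheses are enough. Let $z=(x,a)=(t,y,a)$ be $2n-1$ variables, and fix $0\leq c\leq m$. Let $\mathcal A_c$ be the polynomial ring over $\mathbb Z$ in $z$ and in symbols for all the partial derivatives, of order zero and higher, of unspecified functions $G(x),f_1(z),\ldots,f_c(z)$. The operators $\partial/\partial z_j$ act on $\mathcal A_c$ and commute.

Let $\Theta_c$ consist of the derivation $\theta_0=\partial_t+\sum_ia_i\partial_{y_i}$, and of the derivations $\xi_J$ which send $g$ to a $(c+1)\times(c+1)$ minor of the Jacobian matrix $\partial(f_1,\ldots,f_c,g)/\partial a$. There are no $\xi_J$ when $c=m$.

Let $\chi$ be a homomorphism from $\mathcal A_c$ to a field. We call it \emph{admissible} if $\chi(G)=0$ and $\chi(\nabla G)\neq0$. It \emph{passes the test} $g\in\mathcal A_c$ if either $\chi(g)\neq0$, or $\chi(\theta g)=0$ for all $\theta\in\Theta_c$. A \emph{relation} is a tuple $(g_\alpha)_{|\alpha|\leq A}$ in $\mathcal A_c$ with a distinguished entry $g_*$. We say that $\chi$ \emph{satisfies} it if
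\[
\chi(g_*)\neq0,\qquad\chi\Big(\sum_\alpha g_\alpha x^\alpha\Big)=0,\qquad\chi(g_*\theta g_\alpha-g_\alpha\theta g_*)=0\quad\text{for all }\alpha\text{ and }\theta\in\Theta_c.
\]

\begin{lem}\label{compact}
There are finitely many tests, finitely many relations and a number $p_0$, all depending only on $n$ and $c$, with the following property. An admissible homomorphism to a field of characteristic zero or greater than $p_0$ which passes these tests satisfies one of these relations.
\end{lem}

\begin{proof}
Enumerate all tests and all relations. If the lemma is false, then for each $i$ there is an admissible $\chi_i$, in characteristic zero or greater than $i$, which passes the first $i$ tests and satisfies none of the first $i$ relations. A nonprincipal ultraproduct gives an admissible $\chi$ in characteristic zero which passes every test and satisfies no relation.

Its kernel is stable under $\Theta_c$, so $\Theta_c$ acts on the fraction field $\F$ of its image. Every element $\theta$ of the resulting space $\mathfrak g$ satisfies
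\[
\theta\chi(g)=\sum_j\chi(\partial g/\partial z_j)\,\theta\chi(z_j).
\]
This gives hypothesis (i) of Lemma \ref{leaf}, and taking $g=G$ gives (iii). Hypothesis (ii) holds because $\theta_0^2x=0$ and $\xi_Jx=0$. Take the polynomial given by that lemma, normalize one coefficient to be $1$, and clear denominators. This produces a relation satisfied by $\chi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
Let $G$ define the hypersurface, and let $\delta=\deg G\leq\varepsilon_nk$. All implied constants below are independent of $\varepsilon_n$, which is chosen last. Note that $p\geq k\geq\delta/\varepsilon_n$ is large.

\smallskip
\emph{Step 1. Reduction to smooth points.}
Choose a vector $u$ at which the top degree part of $G$ is nonzero, and put $G_i=\partial_u^iG$. Then $G_\delta$ is a nonzero constant. Define the level of a point or line in the hypersurface to be the least $i$ such that $G_{i+1}$ does not vanish on it. All but at most $\delta\leq k/2$ points on a line have the same level as the line. Hence, for some $i$, the points and lines of level $i$ form a $(k/2,r/2)$-configuration. Pass to it and replace $G$ by $G_i$. Now $G$ vanishes on $L$, and $\nabla G\neq0$ on $P$.

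\smallskip
\emph{Step 2. Passing the tests.}
Choose coordinates as in Section 3. Identify an incidence $(x,\ell)$ with the point $(x,a_\ell)\in K^{2n-1}$, and let $Z_0$ be the set of all incidences. Then $|Z_0|\gtrsim k|L|$. The incidences of $\ell$ lie on the lifted line $t\mapsto(t,b_\ell+ta_\ell,a_\ell)$, along which $\theta_0$ acts as $d/dt$. Call a polynomial \emph{small} if its degree is $O(\delta)$ in $x$ and $O(1)$ in $a$.

Starting with $c=0$, suppose we have a set $Z_c\subseteq Z_0$ with $|Z_c|\gtrsim|Z_0|$, and small polynomials $f_1,\ldots,f_c$ which vanish on $Z_c$ and whose differentials in $a$ are independent at each of its points. Substituting $G$ and the $f_j$ for the symbols turns the tests and relations of Lemma \ref{compact} into small polynomials. Evaluation at a point of $Z_c$ is an admissible homomorphism.

Suppose that at least half of the points $z\in Z_c$ have $g(z)=0$ and $\xi_Jg(z)\neq0$ for some test $g$ and some $J$. Then one test $g$ accounts for $\gtrsim|Z_c|$ of them. Let these points form $Z_{c+1}$, put $f_{c+1}=g$, and continue. The process stops at some $c\leq m$.

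If $g(z)=0\neq\theta_0g(z)$, then $g$ restricts to a nonzero polynomial of degree $O(\delta)$ on the lifted line through $z$. So there are only $O(\delta|L|)=O(\varepsilon_n|Z_0|)$ such incidences. Hence at least a quarter of $Z_c$ passes all the tests. By Lemma \ref{compact}, there is a set $Z\subseteq Z_c$ with $|Z|\gtrsim|Z_0|$ on which one fixed relation is satisfied. Discarding at most half of $Z$, we may assume that each line which occurs in $Z$ occurs $\gtrsim k$ times. Let $\varphi$ be the rational map with coordinates $\varphi_\alpha=g_\alpha/g_*$.

\smallskip
\emph{Step 3. The map $\varphi$ is constant on each line.}
Let $\ell$ occur in $Z$. The small polynomial $g_*\theta_0g_\alpha-g_\alpha\theta_0g_*$ vanishes at $\gtrsim k$ points of its lift, and so on the whole lift. Thus $\varphi_\alpha$ restricts to a rational function of $t$ with zero derivative and degree $O(\delta)<p$. It is therefore a constant $\varphi_\alpha(\ell)$.

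The polynomial $\sum_\alpha\varphi_\alpha(\ell)x^\alpha$ has a coefficient equal to $1$ and vanishes at more than $A$ points of $\ell$. Hence the lines with a given value of $\varphi$ lie in one hypersurface of degree at most $A$.

\smallskip
\emph{Step 4. The map $\varphi$ takes $O(1)$ values at each point.}
Fix $x$. Let $X\subseteq K^m$ be the set of $a$ at which the $f_j$ vanish, the differentials $d_af_j$ are independent, $g_*\neq0$, and all the $\xi_J\varphi_\alpha$ vanish. It contains the slopes of all the incidences of $Z$ at $x$. It is locally closed and defined by $O(1)$ polynomials of degree $O(1)$, so it has $O(1)$ irreducible components.

On $X$ each $d_a\varphi_\alpha$ lies in the span of the $d_af_j$, and so it kills the tangent vectors of $X$. In characteristic zero it follows that $\varphi$ is constant on each component, and hence takes $O(1)$ values on $X$. For polynomials of bounded degree in $a$, this last assertion is a first order sentence about algebraically closed fields. It therefore holds in every sufficiently large characteristic as well.

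\smallskip
Finally, for each value $v$ of $\varphi$ on $Z$, let $P_v$ and $L_v$ be the points and lines of the incidences in $Z$ with that value. Each line of $L_v$ has $\gtrsim k$ points of $P_v$. Step 4 gives $\sum_v|P_v|\lesssim|P|$, while $\sum_vI(P_v,L_v)\geq|Z|\gtrsim r|P|$. So $I(P_v,L_v)\gtrsim r|P_v|$ for some $v$. By Step 3, $(P_v,L_v)$ is the required configuration.
\end{proof}

\section{Sharpness of the main theorems}

We use the standard grid examples. Write $[q]$ for the image of $\{1,\ldots,q\}$ in $K$. For integers $k\leq p$, $e\geq1$ and $2\leq s\leq n$, consider in $K^s\subseteq K^n$ the sets
\[
P=[k]\times[2ke]^{s-1},\qquad L=\{y=b+ta:\ a\in[e]^{s-1},\ b\in[ke]^{s-1}\}.
\]
Each line contains $k$ points of $P$.

For Theorem \ref{furst} take $s=n$ and $e=\lceil(N/k)^{1/2}\rceil$. Then $|P|\lesssim N^{\frac{n-1}2}k^{\frac{n+1}2}$. The lines meet the hyperplane $t=ke$ in a grid of side $\min(ke^2,p)\geq N$. So a polynomial of degree less than $N$ that vanishes on $L$ is divisible by $t-ke$. The quotient again vanishes on $L$, and repeating the argument shows that the polynomial is zero. This completes the proof of Theorem \ref{furst}.

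For Theorem \ref{main} suppose that $2ke<p$. Then $(P,L)$ is a $(k,r)$-configuration with $r=(e/2)^{s-1}$, and
\[
B_j=|L|\sim r^2k^{s-1}\qquad(j\geq s).
\]
Now let $W$ be an irreducible variety of bounded degree and dimension $j<s$ containing a line of $L$. Its section by $t=0$ has dimension $j-1$, so it contains $O((ke)^{j-1})$ of the intercepts $b$. The slopes of the lines in $W$ through a given point form a variety of bounded degree and dimension at most $j-1$, which contains $O(e^{j-1})$ of the slopes $a$. Hence $B_j\lesssim(ke^2)^{j-1}$.

As $k,e\to\infty$, we therefore have $B_j=o(r^2k^{j-1})$ for every $j\neq s$. So in characteristic zero, and in characteristic $p$ in the range $rk\leq p$, no dimension can be omitted from Theorem \ref{main}, and none of its lower bounds can be increased by more than a constant factor.

\begin{thebibliography}{99}

\bibitem{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

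\bibitem{Dvir} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. 22 (2009).

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{ELS} L. Ein, R. Lazarsfeld and K. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. 144 (2001).

\bibitem{EE} J. Ellenberg and D. Erman, \emph{Furstenberg sets and Furstenberg schemes over finite fields}, Algebra Number Theory 10 (2016).

\bibitem{EH} J. Ellenberg and M. Hablicsek, \emph{An incidence conjecture of Bourgain over fields of positive characteristic}, Forum Math. Sigma 4 (2016).

\bibitem{Gan} S. Gan, \emph{Furstenberg set problem and exceptional set estimate in prime fields: dimension two implies higher dimensions}, arXiv:2409.11637.

\bibitem{GK1} L. Guth and N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. 225 (2010).

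\bibitem{GK2} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).

\bibitem{HH} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. 147 (2002).

\bibitem{Jou} J.-P. Jouanolou, \emph{Le formalisme du r\'esultant}, Adv. Math. 90 (1991).

\bibitem{Kollar} J. Koll\'ar, \emph{Szemer\'edi--Trotter-type theorems in dimension 3}, Adv. Math. 271 (2015).

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{Lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{Nadel} A. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. 4 (1991).

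\bibitem{SSS} M. Sharir, A. Sheffer and N. Solomon, \emph{Incidences with curves in $\R^d$}, Electron. J. Combin. 23 (2016), P4.16.

\bibitem{SS} M. Sharir and N. Solomon, \emph{Incidences between points and lines in $\R^4$}, arXiv:1411.0777.

\bibitem{TYZ} J. Tidor, H.-H. H. Yu and Y. Zhao, \emph{Joints of varieties}, Geom. Funct. Anal. 32 (2022).

\bibitem{Walsh} M. N. Walsh, \emph{Concentration estimates for algebraic intersections}, arXiv:1906.05843.

\bibitem{YZ} H.-H. H. Yu and Y. Zhao, \emph{Joints tightened}, Amer. J. Math. 145 (2023).

\bibitem{Zhang} R. Zhang, \emph{Polynomials with dense zero sets and discrete models of the Kakeya conjecture and the Furstenberg set problem}, Selecta Math. 23 (2017).

\bibitem{Zhang2} R. Zhang, \emph{On configurations where the Loomis--Whitney inequality is nearly sharp and applications to the Furstenberg set problem}, Mathematika 61 (2015).

\end{thebibliography}

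\end{document}
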